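# Complex Hénon maps have no linear horseshoes: Zdunik's theorem in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any polynomial automorphism of $\mathbb C^2$ with positive entropy. We prove that the logarithm of its unstable derivative is not cohomologous to a locally constant function on any horseshoe. We deduce Zdunik's theorem for these maps, with no exceptional cases and no hyperbolicity assumption: the measure of maximal entropy never has maximal dimension. Consequently, a hyperbolic automorphism has a measure of full dimension if and only if it preserves volume, and the unstable multipliers of $f$ never lie in a single number field. We also show that stable laminations are never smooth, and that measures of maximal dimension need not be unique.

## 1. Introduction

By a *Hénon map* we mean a polynomial automorphism $f$ of $\mathbb C^2$ of dynamical degree $d\ge2$. Up to conjugacy it is a composition of maps $(z,w)\mapsto(w,P(w)+az)$ [FM]. Its Jacobian $\delta$ is constant. We use the standard notation $K,J^+,J$ of [BS], and write $J^*$ for the closure of the set of saddle periodic points.

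The map $f$ has a unique measure of maximal entropy $\nu_f$, of entropy $\log d$ [BLS]. For an ergodic measure $\nu$ of saddle type, with entropy $h(\nu)$ and positive exponent $\chi(\nu)$, Young's formula [Y] reads
$$\dim_H\nu=\mathcal D(h(\nu),\chi(\nu)),\qquad \mathcal D(h,\chi)=\frac h\chi+\frac h{\chi-\log|\delta|}.$$

In one variable, Zdunik [Z] proved that the measure of maximal entropy of a rational map has smaller dimension than the Julia set, unless the map is monomial, Chebyshev or Lattès. Ji and Xie [JX] proved that only these maps have linear expanding repellers. We address the question of whether there are such exceptional Hénon maps.

### Previous results

* A volume preserving hyperbolic Hénon map has a *measure of full dimension*, that is, an ergodic measure of dimension $\dim_HJ$ (Friedland–Ochs [FO]).
* Wolf [W] showed that for a hyperbolic map with $|\delta|\ne1$ such a measure must be $\nu_f$, and $J$ must then be connected or a Cantor set. He observed that there is no such measure for an open dense set of hyperbolic parameters, and left open whether any example exists. He also asked whether the ergodic measure of maximal dimension is unique.
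* Extending work of Bedford and Kim [BK], Cantat and Dujardin [CD1] proved that no slice of $J^+$ is a rectifiable curve. This gives Zdunik's inequality for dissipative hyperbolic maps with connected $J$.
* They also proved that the unstable multipliers do not lie in one number field, *provided* some saddle $q$ has $\chi(q)>\chi(\nu_f)$, or $f$ is hyperbolic and has two saddles with different exponents [CD1, Theorem D].
* Finally, they showed that $J^+$ is not subordinate to a global real-analytic foliation, nor, when $J$ is disconnected, to one defined near $J^*$. For further rigidity results on multipliers see [CD2].

As far as I know, Zdunik's inequality was open in general, even for hyperbolic maps with Cantor Julia set.

### New results

A *horseshoe* is a compact hyperbolic set $\Lambda$ of an iterate $f^N$ on which $f^N$ is conjugate to a full shift on at least two symbols. Every saddle has transverse homoclinic points [BLS], and so lies in a horseshoe. We call $\Lambda$ *linear* if $\log\|Df^N|_{E^u}\|$ is cohomologous on $\Lambda$ to a locally constant function.

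**Theorem A.** *No Hénon map has a linear horseshoe.*

**Theorem B.** *Let $p$ be a periodic point in a horseshoe $\Lambda$ of a Hénon map. No $C^\infty$ field of complex lines along $W^u_{\rm loc}(p)$ agrees with $E^s$ at the points of $\Lambda$ near $p$. Consequently, near a point of $J^*$, the set $J^+$ is never a union of leaves of a $C^\infty$ foliation by complex curves.*

For holomorphic foliations, the local problem is Question 31 of [H], as discussed in [CD1].

**Theorem C.** *Let $f$ be any Hénon map.*

1. *For every real $t\neq0$ there is an ergodic measure $\nu$ of saddle type with $h(\nu)-t\chi(\nu)>\log d-t\chi(\nu_f)$.*
2. *There are saddle periodic points $p,q$ with $\chi(p)<\chi(\nu_f)<\chi(q)$.*
3. *There is an ergodic measure $\nu$ on $J^*$ with $\dim_H\nu>\dim_H\nu_f$. In particular $\dim_H\nu_f<\dim_HJ^*$.*

**Corollary D.**

1. *A hyperbolic Hénon map has a measure of full dimension if and only if $|\delta|=1$.*
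2. *The unstable multipliers of a Hénon map never lie in a single number field.*
3. *For a real Hénon map, an ergodic SRB measure on $\mathbb R^2$ is never a measure of maximal entropy of $f|_{\mathbb R^2}$.*

Part 1 settles Wolf's first question. A short construction settles the second.

**Proposition E.** *Some hyperbolic Hénon map has at least two ergodic measures of maximal dimension.*

### Method

In one variable, a linear repeller has holomorphic symmetries, which can be continued analytically. Here the corresponding maps are stable holonomies. They are defined only on Cantor sets and need not be holomorphic.

We expand a cross ratio to second order and find that, on a linear horseshoe, one of the two invariant line fields is holomorphic along a transversal (§4). In §3 we show that all higher jets of the corresponding leaves are then holomorphic too. These jets sum to a holomorphic family of entire curves, and the dynamics at infinity forbids such a family.

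The cross ratio is a complex version of the temporal distance function of hyperbolic flows. Expansions along homoclinic orbits appear in [EvS, JX, CD1]. Relating temporal distance to the non-smooth part of the invariant bundles is in the spirit of the templates of [TZ, Le]. Lemma 1 adapts a classical argument of Bernstein.

## 2. Local geometry of a horseshoe

In §§2–4 we replace $f$ by an iterate, so that $f|_\Lambda$ is conjugate to a full shift. We use standard hyperbolic theory [KH]. The bundles $E^s,E^u$ are Hölder complex line bundles, and the coding is Hölder. The set $\Lambda$ has local product structure, and its local stable and unstable slices have positive Hausdorff dimension.

Let $\omega$ be a nonzero constant holomorphic 2-form, so $f^*\omega=\delta\omega$. Write $\mathbb D_R=\{|x|<R\}$, $\mathbb D=\mathbb D_1$, and $\|\cdot\|_R$ for the supremum norm on $\mathbb D_R$.

**The symbol $\varepsilon_n$ denotes any quantity that is $O(\theta^n)$ for some $\theta<1$, uniformly in the variables under consideration.**

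We shall twice use the following elementary fact.

**(E)** Let $\sum P_\gamma(n)\gamma^n$ be a nonempty finite sum, with distinct $\gamma\in\mathbb C^*$ and nonzero polynomials $P_\gamma$. Then it is not $o(\max|\gamma|^n)$.

### Parallel fields

For $z\in\Lambda$ and $0\ne e\in E^s_z$ there is a unique biholomorphism $\psi_e:\mathbb C\to W^s(z)$ with $\psi_e(0)=z$ and $\psi_e'(0)=e$. It depends continuously on $e$, and $f\circ\psi_e=\psi_{Df\,e}$. This is the usual nonstationary Koenigs linearization: if $g_n$ represents $f^n$ in centred charts of the local stable manifolds, then $g_n/g_n'(0)$ converges, uniformly in $z$.

A vector field on a stable leaf is *parallel* if it is a constant multiple of $\psi_e'$. The same definitions apply to unstable leaves. The map $f$ sends parallel fields to parallel fields.

### A chart

Let $p\in\Lambda$ be a fixed point with multipliers $|\lambda|>1>|\mu|$, so that $\lambda\mu=\delta$. Take coordinates in which $W^u_{\rm loc}(p)$ is the $x$-axis, $W^s_{\rm loc}(p)$ is the $y$-axis, and $f$ is linear on both axes.

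Rescale $\omega$ so that $\omega=h\,dx\wedge dy$ with $h(0,0)=1$. Passing to the coordinates $(xh(0,y),\,yh(x,0))$ makes $h=1$ on both axes. Then replacing $y$ by $\int_0^yh(x,t)\,dt$ gives $\omega=dx\wedge dy$. Neither change affects the coordinates on the axes. Since $\det Df=\lambda\mu$ along the axes, we get
$$f(x,y)=(f_1,f_2)=\big(\lambda x(1+xy\,g_1(x,y)),\ \mu y(1+xy\,g_2(x,y))\big).\tag{1}$$
After dilating the coordinates and rescaling $\omega$, the $g_i$ are as small as we wish on a large bidisc, which represents a tiny neighbourhood of $p$.

For small $r>0$ put
$$A=\{|a|\le r:(a,0)\in\Lambda\},\qquad B=\{|b|\le r:(0,b)\in\Lambda\}.$$
Then $\lambda^{-1}A\subset A$ and $\mu B\subset B$. The compact set $A$ has positive dimension, so it is non-polar. The set $A\cap\mathbb D_r$ has no isolated points, and points homoclinic to $p$ are dense in it. The same holds for $B$.

The stable leaf through $(a,0)$ and the unstable leaf through $(0,b)$ contain graphs
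$$S_a=\{x=\xi_a(y),\ |y|<2\},\qquad U_b=\{y=\eta_b(x),\ |x|<2\}.$$
These meet in one point, which belongs to $\Lambda$, and $U_{\mu b}\subset f(U_b)$. They carry parallel fields
$$X_a=e^{-\alpha_a(y)}(\xi_a'(y),1),\qquad Y_b=e^{-\beta_b(x)}(1,\eta_b'(x)),\qquad \alpha_a(0)=\beta_b(0)=0.$$
The functions $\xi_a,\alpha_a,\eta_b,\beta_b$ depend continuously on $a,b$, and vanish identically for $a=b=0$. Set
$$s_k(a)=\xi_a^{(k)}(0).$$

Given $b\in B\setminus\{0\}$, write $b_n=\mu^nb$, $\eta_n=\eta_{b_n}$ and $\beta_n=\beta_{b_n}$. Then
$$\eta_n=b_n(1+\varepsilon_n)\ \text{ on }\mathbb D_2,\qquad\text{hence}\qquad \eta_n'=b_n\varepsilon_n,\quad \eta_n''=b_n\varepsilon_n\ \text{ on }\mathbb D_{3/2}.\tag{2}$$
Indeed, a point of $U_{b_n}$ ends an orbit segment $(u_i,w_i)\in U_{b_i}$, $0\le i\le n$. By (1), $|u_i|\le2\theta^{n-i}$ and $|w_i|\le\theta^i$ for some $\theta<1$. So $w_0=b+\varepsilon_n$ and $w_n=\mu^nw_0\prod_{i<n}(1+O(\theta^n))$.

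For $a\in A$ let $(x_n,y_n)$ be the point $S_a\cap U_{b_n}$. By (2), uniformly in $a$,
$$y_n=b_n(1+\varepsilon_n),\qquad x_n=a+b_ns_1(a)+b_n\varepsilon_n.\tag{3}$$

### Two lemmas

A function on $A$ is *holomorphic at $0$* if it agrees near $0$ with a holomorphic germ. The germ is unique, and we denote it by the same letter.

Since $A$ is non-polar, the two-constants theorem gives $\tau\in(0,1)$ such that
$$\|h\|_1\le\|h\|_A^{\tau}\,\|h\|_{|\lambda|}^{1-\tau}\tag{4}$$
for every bounded holomorphic $h$ on $\mathbb D_{|\lambda|}$, scalar or vector valued. Here $\|h\|_A=\sup_A\|h\|$.

**Lemma 1.** *Let $h_n$ be holomorphic and $O(M^n)$ on a fixed disc about $0$.*

(a) *If $h_n=O(\rho^n)$ on $A$ near $0$ and $\rho'>\rho$, then $h_n=O(\rho'^n)$ on some disc about $0$.*

(b) *If $h_n=h+\varepsilon_n$ on $A$ near $0$, then $h$ is holomorphic at $0$, and $h_n=h+\varepsilon_n$ on some disc about $0$.*

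(c) *If $h_n(x_n(a))$ is uniformly bounded for $a\in A$ near $0$, then for every $\rho>1$ we have $h_n=O(\rho^n)$ on some disc about $0$.*

*Proof.* (a) Take $j_0$ large, and apply (4) to $h_n(\lambda^{-j}\,\cdot)$ for $j=j_0+1,\dots,j_0+k$. Since $\lambda^{-j}A\subset A$, we get $h_n=O((\rho^{1-\kappa}M^\kappa)^n)$ on the disc of radius $|\lambda|^{-j_0-k}$, where $\kappa=(1-\tau)^k$. Now take $k$ large.

(b) Apply (a) to $h_{n+1}-h_n$.

(c) Let $\rho_0$ be the infimum of those $\rho\ge1$ for which $h_n=O(\rho^n)$ on some disc about $0$. For $\rho>\rho_0$, Cauchy's estimate and (3) give $h_n=O(1+(\rho|\mu|)^n)$ on $A$ near $0$. By (a), $\rho_0\le\max(1,\rho_0|\mu|)$. Hence $\rho_0=1$. ∎

The next lemma uses the constant Jacobian to recover the parallel fields from the spacing of the leaves.

**Lemma 2.** *As $a'\to a$ in $A$, uniformly for $|y|\le1$,*
$$\frac{\xi_{a'}(y)-\xi_a(y)}{a'-a}\longrightarrow e^{\alpha_a(y)}.$$

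*Proof.* Let $\Delta_i(y)\in\mathbb C^2$ be the difference of the $f^i$-images of the points $(\xi_{a'}(y),y)$ and $(\xi_a(y),y)$. Put
$$Q_i(y)=\delta^{-i}\omega\big(\Delta_i(y),Df^iX_a(y)\big).$$
Fix a small $\epsilon>0$, and let $n$ be the first time at which $\max_{|y|\le1}\|\Delta_n\|\ge\epsilon$.

The vector $\Delta_0$ is nearly parallel to $E^u_p$, and $\Delta_{i+1}=Df\,\Delta_i+O(\|\Delta_i\|^2)$. So up to time $n$ the $\Delta_i$ stay in the unstable cone field near $\Lambda$ and grow geometrically. In particular $n$ is finite, and $\Delta_i$ makes a definite angle with $Df^iX_a$. Hence $Q_{i+1}/Q_i=1+O(\|\Delta_i\|)$, and $Q_n/Q_0=1+O(\epsilon)$.

As $a'\to a$ we have $n\to\infty$, and the diameters of $f^n(S_a)$ and $f^n(S_{a'})$ tend to $0$. Thus $\Delta_n(y)-\Delta_n(0)\to0$, while $\|\Delta_n\|\asymp\epsilon$. The relative oscillation of the parallel field $Df^nX_a$ also tends to $0$. Therefore $Q_n(y)/Q_n(0)\to1$.

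Finally, $Q_0(y)=(1+o(1))(\xi_{a'}(y)-\xi_a(y))e^{-\alpha_a(y)}$. Letting $\epsilon\to0$ proves the lemma. ∎

## 3. Proof of Theorem B

We may assume that $f$ is a composition of maps $(z,w)\mapsto(w,P(w)+az)$ and that $p$ is fixed. The slope of $E^s$ at $(a,0)$ is $s_1(a)$. Suppose that $s_1$ agrees near $0$ with a $C^\infty$ function.

### Step 1: $s_1$ is holomorphic at $0$

By (1), invariance of $E^s$ says that $s_1(a)-(\lambda/\mu)s_1(a/\lambda)$ is the restriction to $A$ of a holomorphic function on $\mathbb D$.

Choose $k$ with $|\lambda|^k>|\lambda/\mu|$. Write $s_1=P+w$, where $P$ is a polynomial in $a,\bar a$ of degree less than $k$ and $w=O(|a|^k)$. Then on $A$
$$w(a)-(\lambda/\mu)w(a/\lambda)=Q(a)+h(a),$$
where $Q$ is a polynomial in $a,\bar a$ of degree less than $k$, and $h$ is holomorphic and $O(a^k)$.

For $a\in A$ we have $Q(\lambda^{-n}a)=O(|\lambda|^{-kn})$, so $Q(a)=0$ by (E). Hence
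$$w(a)=\sum_{n\ge0}(\lambda/\mu)^nh(\lambda^{-n}a),$$
which is holomorphic on $\mathbb D$.

If $A$ lies in a real line through $0$, then $\bar a$ is a constant multiple of $a$ on $A$, and we are done. Otherwise take nonzero $a',a''\in A$ with $a'/a''\notin\mathbb R$.

Let $a\in A\cap\mathbb D_r$ be homoclinic, say $f^m(a,0)=(0,b)$ with $b\in B$. By Lemma 2 at $0$, the points $S_{\lambda^{-n}a'}\cap U_b$ and $S_{\lambda^{-n}a''}\cap U_b$ have first coordinates asymptotic to $\lambda^{-n}a'$ and $\lambda^{-n}a''$. Pulling back by $f^m$, we see that $A$ accumulates at $a$ along two $\mathbb R$-independent directions. Such points $a$ are dense in $A\cap\mathbb D_r$.

By Lemma 2, $s_1$ has a complex derivative along $A$, and hence so does $P$. It follows that $\bar\partial P=0$ on $A\cap\mathbb D_r$. The two directions also show that a smooth function vanishing on $A\cap\mathbb D_r$ has zero differential there. So all derivatives of $\bar\partial P$ vanish there, and $P$ is holomorphic.

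### Step 2: every $s_k$ is holomorphic at $0$

Suppose that $s_1,\dots,s_k$ are holomorphic at $0$. For $\zeta$ in a small disc $\Omega$ about $0$, let $\mathcal C_\zeta$ be the germ at $(\zeta,0)$ of the curve
$$x=\zeta+\sum_{i=1}^ks_i(\zeta)y^i/i!.$$
It is transverse to the $x$-axis. For $\zeta\in A$ it has the same $k$-jet as $S_\zeta$.

Choose $b\in B\setminus\{0\}$ with $(0,b)\in W^u(p)$, and $N$ with $f^{-N}(U_b)\subset\Omega\times\{0\}$. Then $f^{-N-n}(U_{b_n})\subset\Omega\times\{0\}$ for all $n$. So through each point $(x,\eta_n(x))$ passes a curve $f^{N+n}(\mathcal C_\zeta)$, with $\zeta$ depending holomorphically on $x$.

This curve is transverse to $U_{b_n}$, so the function $\hat y=y-\eta_n(x)$ is a local coordinate on it. Let $F_n(x)$ be the $k$-th derivative, at $\hat y=0$, of its first coordinate with respect to $\hat y$.

The function $F_n$ is holomorphic on $\mathbb D$. The orbit segments involved stay in a fixed compact set. Hence the derivatives of $f^{\pm(N+n)}$ along them, up to order $k$, grow at most exponentially. So does the inverse of the angle of transversality. Therefore $F_n=O(M^n)$ for some $M$.

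For $a\in A$, the point $(x_n,y_n)$ lies in $\Lambda$. The corresponding $\zeta$ is therefore in $A$, and our curve has the same $k$-jet as $S_a$ at this point. On $S_a$ we have $\hat y=y-b_n+b_n\varepsilon_n$, as a holomorphic function of $y\in\mathbb D_2$. Thus
$$F_n(x_n)=\xi_a^{(k)}(b_n)+b_n\varepsilon_n=s_k(a)+b_ns_{k+1}(a)+b_n\varepsilon_n.$$

By Lemma 1(c), $F_n'=O(\rho^n)$ near $0$, with $\rho>1$ as close to $1$ as we wish. So the error term for $x_n$ in (3) changes $F_n$ only by $b_n\varepsilon_n$. On $A$ near $0$ we obtain
$$s_{k+1}(a)=\frac{F_n(a+b_ns_1(a))-s_k(a)}{b_n}+\varepsilon_n.$$
The fraction is holomorphic and exponentially bounded on a fixed disc. By Lemma 1(b), $s_{k+1}$ is holomorphic at $0$.

### Step 3: a holomorphic family of entire curves

For $a\in A$, parametrize the whole stable manifold of $(a,0)$ by
$$\Psi(a,t)=\psi_{X_a(0)}(t)=\sum_{k\ge0}v_k(a)t^k,$$
with values in the original space $\mathbb C^2$.

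On $S_a$ we have $t=\int_0^ye^{\alpha_a}$. By Lemma 2, for each $k\ge1$ the $k$-th derivative of $e^{\alpha_a}$ at $0$ is $s_k'(a)$, for $a\in A$ near $0$. Inverting and composing power series shows that every $v_k$ is holomorphic at $0$.

By (1), $Df$ multiplies the second component of a vector based on the $x$-axis by $\mu$. Hence
$$\Psi(a,\mu t)=f(\Psi(a/\lambda,t))\qquad(a\in A).\tag{5}$$
Since $f$ is polynomial, (5) expresses $v_k(a)$ as a polynomial in $v_0(a/\lambda),\dots,v_k(a/\lambda)$. These identities hold for the germs too. They extend each germ to an entire map $v_k:\mathbb C\to\mathbb C^2$ that agrees with the original $v_k$ on all of $A$. The map $v_0$ parametrizes $W^u(p)$.

We claim that the series $\Psi$ converges on $\mathbb D\times\mathbb C$. Put
$$e_k=\|v_k\|_A,\qquad N_k=\|v_k\|_1,\qquad M_k=\|v_k\|_{|\lambda|},\qquad Z_j(R)=1+\sum_{k\le j}N_kR^k.$$
The maps $\Psi(a,\cdot)$, $a\in A$, form a compact family of entire maps, so $e_k^{1/k}\to0$.

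For $k\le j$, the coefficient of $t^k$ in $f(\sum_{i\le j}v_i(\zeta)t^i)$ is $\mu^kv_k(\lambda\zeta)$. Cauchy's estimate gives, with $C\ge1$ depending only on $f$,
$$M_kR^k\le C|\mu|^{-k}Z_j(R)^d.\tag{6}$$
Combining (6) with (4) and summing over $1\le k\le j$, we get
$$Z_j(R)\le1+N_0+E(R)Z_j(R)^d,\qquad E(R)=C\sum_{k\ge1}|\mu|^{-k}(e_kR^k)^\tau .$$
Here $E(R)$ is finite and tends to $0$ with $R$. Choose $R_0>0$ with $E(R_0)(2+N_0)^d<1$. The continuous function $Z_j$ starts at $1+N_0$ and cannot take the value $2+N_0$ on $[0,R_0]$. So $Z_j(R_0)<2+N_0$ for all $j$.

By (6), $M_k$ grows at most exponentially. Then (4) gives $N_k^{1/k}\to0$, which proves the claim.

### Step 4: the contradiction

Let $G=G^+$ be the forward Green function [BS]. It is continuous and plurisubharmonic, satisfies $G\circ f=d\cdot G$, vanishes exactly on the points with bounded forward orbit, and is pluriharmonic elsewhere.

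Take $c>\sup_{\mathbb D}G\circ v_0$. The open set $\{G\circ\Psi<c\}\subset\mathbb D\times\mathbb C$ is pseudoconvex and contains $\mathbb D\times\{0\}$ and $A\times\mathbb C$. Let $R(\zeta)$ be the radius of the largest disc $\{\zeta\}\times\mathbb D_R$ contained in it.

By Hartogs' theorem, $-\log R$ is subharmonic or identically $-\infty$. It equals $-\infty$ on the non-polar set $A$, so $R\equiv\infty$. Each subharmonic function $G\circ\Psi(\zeta,\cdot)$ is thus bounded on $\mathbb C$, hence constant. In particular,
$$v_1(\zeta)\in\ker\partial G\quad\text{whenever }\zeta\in\mathbb D\text{ and }G(v_0(\zeta))>0.\tag{7}$$

Recall the standard filtration [BS]. For large $R_1$, let $V$ be the closed bidisc of radius $R_1$, and let $V^+=\{|w|\ge\max(|z|,R_1)\}$. Then $W^u(p)\subset V\cup V^+$ and $f(V^+)\subset V^+$. Orbits in $V^+$ grow superexponentially.

On $\{|w|>R_1/2,\ |z|<3|w|\}$, the pluriharmonic function $G-\log|w|$ equals a constant plus $O(1/|w|)$. Hence $\|\partial G(q)\|\asymp1/\|q\|$ for $q\in V^+$.

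Let $q\in V^+$ and $e\in\ker\partial G(q)$. Then $\omega(e,\cdot)=c_0\,\partial G(q)$ for some $c_0$, and so $\omega(Df^me,\cdot)=c_0(\delta/d)^m\partial G(f^mq)$. Therefore
$$\|Df^me\|\le C\,|\delta/d|^m\,\frac{\|q\|}{\|f^mq\|}\,\|e\|.\tag{8}$$

By (5), $v_1(\lambda^n\zeta)=\mu^{-n}Df^n(v_0(\zeta))\,v_1(\zeta)$. While the orbit of $v_0(\zeta)$ is in $V$, the derivative $Df$ is bounded. Once it enters $V^+$, (7) and (8) apply. So $v_1(\lambda^n\zeta)=O(M^n)$ uniformly for $\zeta\in\mathbb D$. Thus the entire map $v_1$ has polynomial growth, and is a polynomial.

As $v_0$ is unbounded, there is $\zeta\in\mathbb D\setminus\{0\}$ for which the orbit of $v_0(\zeta)$ enters $V^+$. For this $\zeta$, (8) gives $v_1(\lambda^n\zeta)\to0$. A polynomial that tends to $0$ along an unbounded sequence vanishes identically. But $v_1(0)\ne0$. This proves the first assertion of Theorem B.

For the second, saddles are dense in $J^*$, so such a foliation would be defined near a saddle $p$. Take a horseshoe containing $p$. Its stable leaves lie in $J^+$. If one of them were transverse to the foliation somewhere, then $J^+$, the boundary of a closed set, would have interior. So the foliation is tangent to $E^s$ near $p$, contradicting the first assertion. ∎

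## 4. Proof of Theorem A

Suppose that $\Lambda$ is linear. The function $\log\|Df|_{E^u}\|+\log\|Df|_{E^s}\|$ is cohomologous to $\log|\delta|$. So $\Lambda$ is also linear for $f^{-1}$, and we may assume $|\delta|\le1$.

### Step 1: the cross ratio

Let $z,z'\in\Lambda$ be close, and put
$$q=W^u_{\rm loc}(z)\cap W^s_{\rm loc}(z'),\qquad q'=W^u_{\rm loc}(z')\cap W^s_{\rm loc}(z).$$
Take nonzero parallel fields $X,X'$ on the stable leaves of $z,z'$, and $Y,Y'$ on their unstable leaves. Define
$$\mathcal R(z,z')=\frac{\omega_z(Y,X)\,\omega_{z'}(Y',X')}{\omega_q(Y,X')\,\omega_{q'}(Y',X)}.$$
This does not depend on the chosen fields. It is continuous, and $\mathcal R(z,z)=1$.

Suppose that $z,z'$ are fixed by $g=f^m$, with unstable multipliers $\ell,\ell'$. Let their itineraries repeat the words $w,w'$ of length $m$. Let $\ell_k$ be the unstable multiplier of $g^{4k}$ at the periodic point whose itinerary repeats $w^{2k}w'^{2k}$. We claim that
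$$\frac{(\ell\ell')^{2k}}{\ell_k}\longrightarrow\mathcal R(z,z').\tag{9}$$

We have $Dg^kY(g^{-k}q)=\ell^kY(q)$ and $Dg^kX'(q)=(\delta^m/\ell')^kX'(g^kq)$. Hence
$$\omega\big(Dg^{2k}Y(g^{-k}q),\,X'(g^kq)\big)=(\ell\ell')^k\,\omega_q(Y,X').$$
Trivialize $E^u$ over the Cantor set $\Lambda$ by a Hölder section, and normalize $Y,Y'$ to agree with it at $z,z'$. In this trivialization, the derivative along the orbit segment from $g^{-k}q$ to $g^kq$ is
$$(1+o(1))\,(\ell\ell')^k\,\frac{\omega_q(Y,X')}{\omega_{z'}(Y',X')}.$$
The symmetric formula holds for $q'$. The periodic orbit follows these two segments in turn, at distance $\varepsilon_k$ throughout. So $\ell_k$ is $1+o(1)$ times the product of the two derivatives, which proves (9).

Now use linearity. The locally constant function depends on a bounded window of symbols. If $z,z'$ are close enough, their itineraries agree on this window. Its sum over the cycle $w^{2k}w'^{2k}$ is then, for large $k$, exactly $2k$ times the total of its sums over the cycles $w$ and $w'$. Thus $|\ell_k|=|\ell\ell'|^{2k}$. By (9) and the density of periodic points,
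$$|\mathcal R(z,z')|=1\quad\text{for all sufficiently close }z,z'\in\Lambda.\tag{10}$$

### Step 2: choice of the base point

We also need to control the argument of $\mathcal R$. By uniform hyperbolicity there is an integer $k_0\ge3$ such that $|\lambda|^{-k_0}<|\mu|^3$ whenever $f^np=p\in\Lambda$ and $\lambda,\mu$ are the multipliers of $f^n$ at $p$. Call the pair $(p,n)$ *resonant* if
$$\lambda^{-i}\mu^j\in\mathbb R_{>0}\quad\text{for some }0\le i,j\le2k_0,\ (i,j)\ne(0,0).$$

*Case I: every pair is resonant.* In (9), let $k\to\infty$ along a sequence for which the arguments of $\ell^k,\ell'^k,\delta^k$ tend to $0$ modulo $2\pi$. Resonance gives $\ell_k^{-(i+j)}\delta^{4kmj}>0$, and we may fix $(i,j)$ by passing to a subsequence. By (9) and (10), $\mathcal R(z,z')$ is a root of unity of order at most $4k_0$. By continuity, $\mathcal R=1$ on all sufficiently close pairs. In this case let $p$ be any fixed point in $\Lambda$.

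*Case II: some pair $(p,n)$ is not resonant.* Take this $p$ and replace $f$ by $f^n$.

Use the chart of §2 at $p$, with $r$ small. For $a\in A$ and small bounded holomorphic functions $\eta,\beta$ on $\mathbb D$, define
$$\Phi_a(\eta,\beta)=\alpha_a(y)+\beta(x)-\log\big(1-\xi_a'(y)\eta'(x)\big),$$
where $(x,y)$ is the intersection of $S_a$ with the graph of $\eta$.

At the point $S_a\cap U_b$ we have $\omega(Y_b,X_a)=e^{-\Phi_a(\eta_b,\beta_b)}$, and this equals $1$ if $ab=0$. Hence
$$\mathcal R(p,S_a\cap U_b)=e^{-\Phi_a(\eta_b,\beta_b)}.$$
So $\operatorname{Re}\Phi_a(\eta_b,\beta_b)=0$ on $A\times B$. In Case I, $\Phi_a(\eta_b,\beta_b)=0$.

**Lemma 3.** *In both cases, for each $b\in B\setminus\{0\}$, we have $\beta_n=\varepsilon_n$ on $\mathbb D$, and*
$$\Phi_a(\eta_n,\beta_n)=b_n^2\varepsilon_n\quad\text{uniformly in }a\in A.$$

*Proof.* Let $\mathcal B$ be the Banach space of pairs $(\eta,\beta)$ of bounded holomorphic functions on $\mathbb D$ with $\beta(0)=0$. For small $\eta$, the map $x\mapsto f_1(x,\eta(x))$ has an inverse $\iota$ sending $\mathbb D$ into a fixed smaller disc, with $\iota(0)=0$ and $\iota'(0)=1/\lambda$. The graph transform
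$$\mathcal T(\eta,\beta)=\big(f_2(\iota,\eta\circ\iota),\ \beta\circ\iota+\log(\lambda\iota')\big)$$
is holomorphic near $0\in\mathcal B$ and fixes $0$. The sequence $z_n=(\eta_n,\beta_n)$ tends to $0$ and satisfies $z_{n+1}=\mathcal Tz_n$.

The operator $L=D\mathcal T(0)$ factors through restriction to a smaller disc, so it is compact. It is triangular, with diagonal blocks $\eta\mapsto\mu\,\eta(\cdot/\lambda)$ and $\beta\mapsto\beta(\cdot/\lambda)$. Its nonzero spectrum therefore lies in the semigroup
$$\Gamma=\{\lambda^{-i}\mu^j:\ i,j\ge0,\ (i,j)\neq(0,0)\}.$$
In particular $z_n=O(\theta^n)$ for some $\theta<1$. This proves the first assertion, and finishes Case I.

By an *exponential sum* we mean a finite sum $\sum_{\gamma\in\Gamma}P_\gamma(n)\gamma^n$ with vector-valued polynomials $P_\gamma$. We claim that for every $\rho>0$ there is an exponential sum $E_n$ with $z_n=E_n+O(\rho^n)$.

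This holds for $\rho=\theta$. Assume it for some $\rho\le\theta$. Since $\mathcal T-L$ vanishes to second order and $\Gamma$ is a semigroup, Taylor's formula gives
$$z_{n+1}=Lz_n+E_n'+O((\rho\theta)^n)$$
with $E_n'$ an exponential sum.

The equation $u_{n+1}=Lu_n+E_n'$ has a solution that is an exponential sum. Indeed, for each $\gamma$, the operator $L-\gamma$ is the direct sum of an invertible operator and a finite-dimensional nilpotent one. The difference $r_n=z_n-u_n$ satisfies $r_{n+1}=Lr_n+O((\rho\theta)^n)$.

Choose $\rho'\in(\rho\theta,\rho\sqrt\theta)$ that is not the modulus of an eigenvalue, and split the spectrum at radius $\rho'$. Solving forwards on the inner part and backwards on the outer part gives $r_n=L^nc+O(\rho'^n)$, with $c$ in the finite-dimensional outer spectral subspace. As $L^nc$ is an exponential sum, the claim holds for $\rho'$. Iterating proves the claim.

The map $\Phi$ is holomorphic from a neighbourhood of $0\in\mathcal B$ to $C(A)$, and $\Phi(0)=0$. So
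$$\Phi(z_n)=\sum_{\gamma\in\Gamma,\ |\gamma|\ge|\mu|^3}P_\gamma(n)\gamma^n+O(|\mu|^{3n}),$$
with $C(A)$-valued polynomials $P_\gamma$.

The elements $\gamma$ occurring here have $i,j\le k_0$. In Case II, no two of them, equal or not, satisfy $\gamma'=\bar\gamma$, since that would give $\gamma\gamma'>0$. Apply (E), for each $a$, to the identity $\Phi_a(z_n)+\overline{\Phi_a(z_n)}=0$. It gives $P_\gamma=0$ whenever $|\gamma|>|\mu|^3$. Hence $\Phi(z_n)=O(n^C|\mu|^{3n})=b_n^2\varepsilon_n$. ∎

### Step 3: expansion to second order

Fix $b\in B\setminus\{0\}$, and write $\alpha_a(y)=c_1(a)y+c_2(a)y^2+O(y^3)$. By (2) and (3),
$$y_n=\eta_n(a)+b_n^2\varepsilon_n,\qquad \xi_a'(y_n)\eta_n'(x_n)=s_1(a)\eta_n'(a)+b_n^2\varepsilon_n.$$
Lemma 3 therefore reads
$$\beta_n(x_n)+c_1(a)\eta_n(a)+c_2(a)b_n^2+s_1(a)\eta_n'(a)=b_n^2\varepsilon_n.\tag{11}$$

Since $\beta_n=\varepsilon_n$, we have $\beta_n(x_n)=\beta_n(a)+b_n\varepsilon_n$. So to first order, (11) says that $\beta_n/b_n=-c_1+\varepsilon_n$ on $A$. By Lemma 1(b), $c_1$ is holomorphic at $0$, and this estimate holds on a disc about $0$. Cauchy's estimates and (3) now give, for $a\in A$ near $0$,
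$$\beta_n(x_n)=\beta_n(a)-b_n^2c_1'(a)s_1(a)+b_n^2\varepsilon_n.$$

Put
$$H_n=\frac{\beta_n+c_1\eta_n}{b_n^2},\qquad m_n=\frac{\eta_n'}{b_n^2}.$$
These functions are holomorphic and exponentially bounded on a fixed disc. Equation (11) becomes
$$H_n+s_1m_n+(c_2-c_1's_1)=\varepsilon_n\quad\text{on $A$ near }0.$$
The term in parentheses does not depend on $b$. Take a second point $\tilde b\in B\setminus\{0\}$, with corresponding functions $\tilde H_n,\tilde m_n$. Subtract the two relations and multiply by $\delta^n$, recalling that $|\delta|\le1$. With $D_n=\delta^n(m_n-\tilde m_n)$, we get
$$s_1D_n=-\delta^n(H_n-\tilde H_n)+\varepsilon_n\quad\text{on $A$ near }0.\tag{12}$$

### Step 4: the dichotomy

We compute the limit of $D_n$. Invariance of the unstable leaves says
$$\eta_{n+1}\big(f_1(x,\eta_n(x))\big)=f_2(x,\eta_n(x)).\tag{13}$$
By (1) and (2), for $|\lambda x|\le1$ this gives
$$\eta_{n+1}(\lambda x)=\mu\eta_n(x)+\mu b_n^2\,x\,g_2(x,0)+b_n^2\varepsilon_n.$$
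Differentiating and dividing by $\mu b_n^2$, we find
$$\delta\,m_{n+1}(\lambda x)=m_n(x)+\big(xg_2(x,0)\big)'+\varepsilon_n\qquad(|\lambda x|\le1/2).$$
Hence $D_{n+1}(x)=D_n(x/\lambda)+\varepsilon_n$ on $\mathbb D_{1/2}$. So $D_n(x)=D_k(\lambda^{k-n}x)+\varepsilon_k$ for $n\ge k$, and $D_n$ converges uniformly on $\mathbb D_{1/2}$ to a constant.

Differentiating (13) at $x=0$ gives the exact relation $\delta m_{n+1}(0)=m_n(0)+g_2(0,b_n)$. The constant is therefore $\kappa(b)-\kappa(\tilde b)$, where
$$\kappa(b)=\frac{\eta_b'(0)}{b^2}+\sum_{i\ge0}\delta^i\big(g_2(0,\mu^ib)-g_2(0,0)\big).$$
The series is holomorphic in $b\in\mathbb D$. There are two possibilities.

* If $\kappa$ is constant on $B\setminus\{0\}$, then $b\mapsto\eta_b'(0)$ is the restriction of a holomorphic function. This is the slope of $E^u$ along $W^s_{\rm loc}(p)$, so Theorem B fails for $f^{-1}$.
* Otherwise choose $b,\tilde b$ with $\kappa(b)\ne\kappa(\tilde b)$. For large $n$ we can divide (12) by $D_n$. Lemma 1(b) then shows that $s_1$ is holomorphic at $0$, so Theorem B fails for $f$.

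Both are impossible, and Theorem A is proved. ∎

## 5. Proofs of Theorem C and Corollary D

We treat two settings together. In the complex setting, $X=K$ and $\nu_0=\nu_f$. In the real setting, $f$ has real coefficients, $X=K\cap\mathbb R^2$, and $\nu_0$ is an ergodic measure of maximal entropy of $f|_X$, with positive entropy. In both settings $\nu_0$ is of saddle type, by Ruelle's inequality.

We use two published results.

**Coding theorem** (Sarig [S1], Ben Ovadia [BO]; see also [BCS, Part III]). Let $\nu_0$ be an ergodic hyperbolic measure of saddle type for a smooth diffeomorphism $f$ of a closed manifold. There are a countable Markov shift $(\Sigma,\sigma)$ and a Hölder map $\pi$ with $\pi\sigma=f\pi$ and the following properties.

* The measure $\nu_0$ has an ergodic lift $\hat\nu_0$, and $\pi$ preserves the entropy of invariant measures.
* The map $\pi$ is finite-to-one on the set of sequences that repeat some symbol infinitely often in the past and some symbol infinitely often in the future.
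* There is a Hölder invariant splitting $E^s\oplus E^u$ over $\Sigma$. At every point, $E^s$ is exponentially contracted in the future and $E^u$ in the past.

**Gibbs property** (Buzzi–Sarig [BuS]; see [S2] for two-sided shifts). Let $\phi$ be bounded and Hölder on an irreducible countable Markov shift of finite entropy. Suppose it has an equilibrium state $\hat\rho$, with pressure $P(\phi)$, and let $R$ be a vertex. Then, uniformly over loops $w$ at $R$,
$$\hat\rho[wR]\asymp\exp\big(\phi(w)-|w|P(\phi)\big),$$
where $\phi(w)$ is the sum of $\phi$ over the cycle $w$. This follows from their description of $\hat\rho$ as an eigenmeasure of the transfer operator times an eigenfunction whose logarithm is bounded on $[R]$.

Extend $f$ from a large ball to a smooth diffeomorphism of $S^4$, or of $S^2$ in the real setting, and apply the coding theorem. Passing to a higher block presentation, we may assume that every $\pi[R]$ has small diameter.

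Keep only the vertices charged by $\hat\nu_0$. By ergodicity, the resulting shift $\Sigma$ is irreducible. The orbits it codes stay near $X$, so they are bounded orbits of the original map. Thus $\pi(\Sigma)\subset X$, and $\hat\nu_0$ has maximal entropy on $\Sigma$.

The function $\varphi=\log\|Df|_{E^u}\|$ is bounded and Hölder on $\Sigma$. For ergodic $\hat\rho$ we have $\int\varphi\,d\hat\rho=\chi(\pi_*\hat\rho)$.

**Lemma 4.** *For $t\ne0$, the measure $\hat\nu_0$ is not an equilibrium state of $-t\varphi$.*

*Proof.* Suppose it is. Compare the Gibbs estimates for the potentials $0$ and $-t\varphi$ on the loops $w^k$, and let $k\to\infty$. We find that $\varphi(w)/|w|$ is the same for all loops $w$ at a given vertex $R$.

Since the entropy is positive, there are distinct loops $w_0,w_1$ at $R$ of equal length. The points $\pi(\dots w_0.w_0w_0\dots)$ and $\pi(\dots w_0.w_1w_0\dots)$ are distinct. Otherwise infinitely many shifts of the second sequence would have the same image.

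By continuity, for large $N$ the map $\pi$ is injective on the set of bi-infinite concatenations of the blocks $w_0^Nw_0w_0^N$ and $w_0^Nw_1w_0^N$. The image is compact and carries a continuous invariant splitting that is hyperbolic at every point. By compactness it is uniformly hyperbolic, so it is a horseshoe. In the real setting we complexify the splitting.

All periodic orbits of this horseshoe have the same exponent. By Livšic's theorem it is linear, contradicting Theorem A. ∎

**Proof of Theorem C.** By Lemma 4 and ergodic decomposition, for each $t\neq0$ some ergodic measure $\hat\rho_t$ on $\Sigma$ has a larger value of $h-t\chi$ than $\hat\nu_0$. Its projection proves part 1.

Since $h(\hat\rho_t)\le\log d$, we have $\chi(\hat\rho_1)<\chi(\nu_f)<\chi(\hat\rho_{-1})$. Close long typical orbit segments of these two measures into loops. As $\varphi$ is Hölder, the resulting saddles have exponents arbitrarily near $\chi(\hat\rho_{\pm1})$. This proves part 2.

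For part 3, let $t=-\partial_\chi\mathcal D/\partial_h\mathcal D>0$, evaluated at $(\log d,\chi(\nu_f))$. Then $\mathcal D$ has positive derivative at this point in the direction of $(h(\hat\rho_t),\chi(\hat\rho_t))$. It suffices to approximate each point of the segment between them by the pair $(h,\chi)$ of an ergodic measure.

This is a standard construction. Let $\hat\rho$ be either endpoint measure, and let $\epsilon>0$. Apply the Birkhoff and Shannon–McMillan theorems, and join the resulting typical words to $R$ by fixed paths. For some arbitrarily large $n$, this gives a finite family of loops at $R$ of length $n$. Its cardinality is $e^{n(h(\hat\rho)+O(\epsilon))}$, and the $\varphi$-average on each loop is $\chi(\hat\rho)+O(\epsilon)$.

Concatenate loops from the two families in the required proportions, to get a finite family of words of one length. The uniform Bernoulli measure on these words, averaged under $\sigma$, is the required ergodic measure. Its projection is supported in the closure of the saddles. ∎

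**Proof of Corollary D.**

1. If $|\delta|=1$, a measure of full dimension exists by [FO] or [W, Theorem 4.1]. If $|\delta|\ne1$, it would equal $\nu_f$ by [W, Theorem 1.2], contradicting Theorem C(3).
2. By [CD1, Theorem D], the conclusion holds whenever some saddle satisfies $\chi(q)>\chi(\nu_f)$. Theorem C(2) provides such a saddle.
3. An SRB measure satisfies Pesin's formula $h=\chi>0$. Ruelle's inequality gives $h\le\chi$ for all measures of saddle type on $\mathbb R^2$. An SRB measure of maximal entropy would thus contradict Lemma 4 in the real setting, with $t=1$. ∎

## 6. Proof of Proposition E

Non-uniqueness for piecewise linear horseshoes was found by Rams [Ra]. We produce it among Hénon maps by a continuity argument.

Let $n_1=N^7$, $n_2=N^{18}$ and $c\in[\frac12,\frac32]$. Put
$$f_c(z,w)=\big(w,P(w)+e^{-cT}z\big),\qquad P(w)=e^{3T}\big(w^{n_1}-e^{-2Tn_1/(n_1-1)}\big)\big(w^{n_2}-1\big).$$
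Fix $N\ge2$ and let $T$ be large. Then $P^{-1}(\overline{\mathbb D}_4)$ consists of $n_1+n_2$ disjoint discs in $\mathbb D_{3/2}$, each mapped univalently. We have $|P'|\sim n_1e^T$ on the $n_1$ discs around the small roots, and $|P'|\sim n_2e^{3T}$ on the others. Also $|P(w)|>3|w|$ for $|w|\ge2$.

The contraction principle and the cone criterion now show that $f_c$ is hyperbolic, and that $J=K$ is a full shift on $n_1+n_2$ symbols. If an ergodic measure $\nu$ gives mass $q$ to the second group of symbols, then
$$\chi(\nu)=T(1+2q)+O_N(1),\qquad h(\nu)\le(7+11q)\log N+\log2.$$

Given $\epsilon>0$, choose $N$ and then $T$ large. Uniformly in $c$ and $\nu$, we get
$$\frac{T\dim_H\nu}{\log N}\le F_c(q)+\epsilon,\qquad F_c(q)=(7+11q)\Big(\frac1{1+2q}+\frac1{1+2q+c}\Big).$$
For the uniform Bernoulli measures on the two groups, the left side is at least $F_c(0)-\epsilon$ and $F_c(1)-\epsilon$ respectively.

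A computation gives
$$F_1(q)=\frac{21}2-\frac{q(1-q)}{(1+q)(1+2q)},\qquad \partial_cF_c(q)\big|_{c=1}=-\frac{7+11q}{4(1+q)^2}.$$
The last expression is strictly increasing in $q\in[0,1]$. So there is a small interval $I=[c_-,c_+]$ about $1$ with
$$F_{c_-}(0)>\max_{[1/2,1]}F_{c_-},\qquad F_{c_+}(1)>\max_{[0,1/2]}F_{c_+},\qquad F_c(\tfrac12)<F_c(0)\ \text{ for }c\in I.$$

Take $\epsilon$ small enough. Then every measure of maximal dimension has $q<\frac12$ when $c=c_-$, has $q>\frac12$ when $c=c_+$, and has $q\ne\frac12$ for all $c\in I$.

By [W, Theorem 5.1], measures of maximal dimension exist, and each is the equilibrium state of $-t\log\|Df_c|_{E^u}\|$ for some $t\in[0,2]$. The dimension and the mass $q$ of this equilibrium state are continuous in $(c,t)$. Hence the set of $c\in I$ admitting a measure of maximal dimension with $q\le\frac12$ is closed, and so is the corresponding set for $q\ge\frac12$.

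These two nonempty closed sets cover $I$, so they meet. At a common point, $f_c$ has two distinct measures of maximal dimension. ∎
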